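\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}

\title{\bfseries Classification of Isolated Boundary Singularities for the Critical Semilinear Elliptic Equation in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider positive solutions of the Sobolev critical equation in the half-space that vanish on the boundary except at one point. Wang and Xiong (2026) constructed a continuum of log-periodic solutions and asked whether it contains all periodic solutions. We prove that, in every sufficiently large dimension, it contains all positive solutions up to dilation. No growth bound, periodicity or monotonicity is assumed. A solution is determined up to dilation by its Pohozaev invariant, whose range we identify. In these dimensions this is the boundary counterpart of the classification of Caffarelli--Gidas--Spruck (1989).
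\end{abstract}

\section{Introduction}

By the theorem of Caffarelli--Gidas--Spruck \cite{CGS}, a positive singular solution of the Sobolev critical equation in $\mathbb R^N\setminus\{0\}$ is radial. An elementary phase plane analysis then shows that these solutions form a single family, the Fowler solutions, parametrized up to dilation by the Pohozaev invariant. They model all isolated interior singularities \cite{CGS,KMPS}.

For a singularity on a Dirichlet boundary the model problem is
\begin{equation}\label{eq:half}
-\Delta u=\tfrac{N(N-2)}4\,u^{\frac{N+2}{N-2}}\quad\text{in }\mathbb R^N_+,\qquad u=0\quad\text{on }\partial\mathbb R^N_+\setminus\{0\},
\end{equation}
where $u\in C^2(\mathbb R^N_+)\cap C(\overline{\mathbb R^N_+}\setminus\{0\})$ and the constant is a normalization. Put $n=N-2$, $t=-\log|x|$, $\theta=x/|x|$ and $u=|x|^{-n/2}v(t,\theta)$. Then
\begin{equation}\label{eq:cyl}
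-v_{tt}-\Delta_{\mathbb S^{N-1}}v+\tfrac{n^2}4v=\tfrac{nN}4v^{\frac{N+2}{n}}\quad\text{in }\mathbb R\times\mathbb S^{N-1}_+,\qquad v=0\quad\text{on }\mathbb R\times\partial\mathbb S^{N-1}_+ .
\end{equation}
The Pohozaev invariant, which does not depend on $t$, is
\[
\cH(v)=\frac1{|\mathbb S^{N-2}|}\int_{\mathbb S^{N-1}_+}\Bigl(\tfrac12|\nabla_\theta v|^2-\tfrac12v_t^2+\tfrac{n^2}8\bigl(v^2-v^{\frac{2N}n}\bigr)\Bigr)\dd\theta .
\]

Bidaut-V\'eron--Ponce--V\'eron \cite{BVPV07,BVPV11} described boundary singularities for subcritical exponents. They showed that \eqref{eq:cyl} has exactly one positive solution $\phi$ independent of $t$, and asked whether $\phi$ governs all singularities in the critical case. Del Pino--Musso--Pacard \cite{DMP} asked whether there are periodic solutions. Xiong \cite{X} proved axial symmetry, and the scale invariant upper bound away from the axis. Wang--Xiong \cite{WX} then constructed a connected set $\mathscr C$ of positive periodic solutions which contains $\phi$ and a sequence concentrating on the axis. Its members other than $\phi$ are \emph{bumpy}: after a translation they are even in $t$ and strictly decreasing in $t$ on a half period. They left open whether every nonstationary periodic solution is bumpy and lies in $\mathscr C$.

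Behind this question is the classification of all positive solutions of \eqref{eq:cyl}. Axial symmetry leaves a partial differential equation in two variables, so nothing obviously excludes secondary branches, quasiperiodic solutions or chaotic ones. We solve the classification problem in high dimensions.

\begin{theorem}\label{thm:main}
There is $N_0$ such that the following hold for all $N\ge N_0$.
\begin{enumerate}
\item[(i)] Every positive solution of \eqref{eq:cyl} satisfies $0<\cH(v)\le\cH(\phi)$.
\item[(ii)] For each $H\in(0,\cH(\phi)]$ there is, up to translation in $t$, exactly one positive solution $v_H$ with $\cH(v_H)=H$.
\item[(iii)] If $H=\cH(\phi)$, then $v_H=\phi$. Otherwise $v_H$ is periodic and bumpy, and a translate of it belongs to $\mathscr C$.
\end{enumerate}
\end{theorem}

This determines the profile of every singularity on a flat boundary.

\begin{theorem}\label{thm:local}
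Let $N\ge N_0$. Let $u>0$ solve the equation in \eqref{eq:half} in the unit half-ball and vanish on its flat boundary except at $0$. Put $H=\cH(v)$. Then either $H=0$ and the singularity is removable, or $0<H\le\cH(\phi)$ and there is a function $\varsigma$ such that
\[
v(t+s,\theta)=v_H(\varsigma(t)+s,\theta)\,(1+o(1))\qquad\text{as }t\to\infty,
\]
uniformly in $\theta$ and for bounded $s$. In particular, $v(t,\cdot)\to\phi$ if and only if $H=\cH(\phi)$.
\end{theorem}

The proof does not give a value for $N_0$, and the classification in low dimensions remains open. We do not prove that the phase $\varsigma(t)-t$ converges, and we do not address the conjecture of \cite{WX} on the largest period.

The closest results concern other equations in two variables. Jin--Liao--Xiong \cite{JLX} and Bogo \cite{B} classified the singular solutions of the boundary Yamabe equation, in which the nonlinearity lies in the boundary condition. The argument of \cite{JLX} rests on a spectral gap on cross-sections. Wei--Yang \cite{WY} classified the solutions of the planar cubic Schr\"odinger equation that decay in one direction. In \eqref{eq:cyl} a concentrated bubble has a second soft mode, its scale, which is fixed only by weak interactions with its neighbors and with the boundary. We therefore argue differently.

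An axially symmetric solution solves an autonomous equation on half of the hyperbolic plane, and the scale of a bubble becomes its height above the boundary geodesic. We attach to each point the center of an osculating bubble. The components of this map are positive solutions of one linear equation, and a nodal argument of Rad\'o--Kneser type (compare \cite{AN}) shows that the map has no critical points. This yields monotonicity properties and an energy bound in terms of $\cH$.

For large $N$ these facts force every solution to concentrate at a single height, determined by $\cH$. The solution is either a continuous ridge or a chain of separated bubbles. The limit equation has a logarithmic nonlinearity, as in the passage from the Sobolev to the logarithmic Sobolev inequality \cite{BP}. We then compare the solution with the member of $\mathscr C$ that has the same invariant. The invariant fixes the tension of the chain, which pulls it toward the boundary, and the boundary pushes back with a pressure that decreases with the height. Hence the difference of the heights obeys a maximum principle. The use of fluxes of Killing fields follows Korevaar--Kusner--Solomon \cite{KKS} and Gui \cite{G}.

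\medskip
\noindent\textit{Organization of the paper.}
Section \ref{sec:hyp} treats a fixed dimension. Section \ref{sec:unif} contains estimates that are uniform in $N$, and Section \ref{sec:loc} locates the solution. Uniqueness is proved for ridges in Section \ref{sec:ridge} and for chains in Section \ref{sec:chain}. The theorems are deduced in Section \ref{sec:end}.

\medskip
\noindent\textit{Notation.}
We write $n=N-2$, $z=\theta_N$, $\varepsilon=N^{-1/2}$ and $E(s)=\frac n2\log\cosh s$. From Section \ref{sec:unif} on, positive constants $c,C$ do not depend on $N$ or on the solution, and $a\asymp b$ means $cb\le a\le Cb$. The letter $\kappa$ denotes a small number that is fixed before $N\to\infty$.

\section{The equation on the hyperbolic plane}\label{sec:hyp}

\subsection{Boundedness and symmetry}

\begin{lemma}\label{lem:bdd}
A positive solution of \eqref{eq:cyl} on $\{t>0\}$ is bounded on $\{t\ge1\}$.
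\end{lemma}

\begin{proof}
By \cite{X}, $v$ is bounded for $t\ge1$ outside any neighborhood $\{z>1-\kappa\}$ of the axis. Suppose that $v_k=v(t_k+\cdot,\cdot)$ is not locally bounded for some $t_k\to\infty$. We use the local blow-up theory for the critical equation in Euclidean domains: Schoen's Harnack inequality and energy bound \cite{CL,LZ}, and the analysis of isolated blow-up points \cite{Li}. Along a subsequence, the blow-up points form a discrete set and are isolated simple. If $M_k\to\infty$ is the height of one of the peaks, then $M_kv_k$ converges off this set to a positive solution $h$ of the linear equation. At each point of the set, $h$ has a pole whose regular part, in Euclidean coordinates, vanishes at the pole. The convergence holds up to the lateral boundary by the boundary Harnack inequality. Since $M_k^2\cH(v)$ converges, $\cH(v)=0$, and the quadratic part of the invariant of $h$ is zero.

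Now $h$ is a positive combination of Dirichlet Green functions with poles on the axis, plus a nonnegative combination of $ze^{\pm Nt/2}$. On a slab without poles expand $h=\sum_l(A_le^{-\gamma_lt}+B_le^{\gamma_lt})\Phi_l$ in Dirichlet eigenfunctions of the hemisphere with $\Phi_l(e_N)\ge0$. Then $A_l,B_l\ge0$, and the invariant is a positive multiple of $\sum\gamma_l^2A_lB_l$. Thus $A_1B_1=0$ on every such slab, which forces $h$ to be a multiple of a single Green function. The regular part of the Green function of the half-space is negative, a contradiction.
\end{proof}

In the rest of this section $N\ge5$ and $v$ is a positive solution on the whole cylinder. By Lemma \ref{lem:bdd}, applied to $v(\pm t,\cdot)$, it is bounded in $C^3$. Neither $0$ nor $\infty$ is a removable singularity of $u$, by the half-space Liouville theorem \cite{GS}. Hence, by moving spheres \cite[Proposition 1.1]{X}, $u$ and its Kelvin transform depend only on $(|x'|,x_N)$ and decrease in $|x'|$. So $v=v(t,z)$. With $g=\frac n2v+zv_z$, put
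\[
\hat\eta_\pm=e^{\pm t}(g\pm v_t),\qquad \hat\eta_0=v_z .
\]
The monotonicity says that $\hat\eta_\pm\ge0$. Differentiation of \eqref{eq:cyl} shows that all three functions solve
\begin{equation}\label{eq:hat}
\hat\eta_{tt}+(1-z^2)\hat\eta_{zz}-(N+1)z\hat\eta_z+\bigl(\tfrac{N(N+2)}4v^{4/n}-\tfrac{N^2}4\bigr)\hat\eta=0 .
\end{equation}
The differential operator is the Laplacian of $\mathbb R\times\mathbb S^{N+1}_+$. For maximum principles the axis $z=1$ therefore consists of interior points. In particular $\hat\eta_\pm>0$ for $0<z\le1$.

\subsection{Conservation laws}

Put $z=\tanh y$ and $w=v\cosh^{-n/2}y$. The set $\Omega=\{y>0\}$ with the metric $\mathrm dy^2+\cosh^2y\,\mathrm dt^2$ is half of the hyperbolic plane $\mathbb H^2$. We call $y$ the height and the lines $t=\mathrm{const}$ vertical. The axis is $y=\infty$. From now on $\nabla$, $\Delta$ and $\dist$ refer to this metric. The equation becomes
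\begin{equation}\label{eq:w}
\Delta w=F'(w)\ \text{ in }\Omega,\qquad w(t,0)=0,\qquad F(w)=\tfrac{n(n-2)}8w^2-\tfrac{n^2}8w^{2N/n}.
\end{equation}
The bubbles are $U=e^{-E(R)}$, where $R$ is the distance to a point of $\mathbb H^2$.

For a Killing field $K$, the field $\mathsf T_K(w)=(\frac12|\nabla w|^2+F(w))K-(Kw)\nabla w$ is divergence free. A \emph{cut} is a curve from the axis to the boundary. Put $\mathsf e=\frac12(w_y^2-w_t^2/\cosh^2y)+F(w)$. The flux of $\mathsf T_{\partial_t}$ through any cut is $\cH=\int_0^\infty\mathsf e\cosh y\dd y$. Define
\[
f(t)=\int_0^\infty\mathsf e\sinh y\dd y,\qquad P(t)=\tfrac12w_y(t,0)^2 .
\]
The divergence theorem for $K_s=\cosh(t-s)\tanh y\,\partial_t-\sinh(t-s)\,\partial_y$ gives
\begin{equation}\label{eq:f}
f'=-\int_0^\infty\frac{w_tw_y}{\cosh y}\dd y,\qquad f-f''=P .
\end{equation}
The flux of $\mathsf T_{K_s}$ through a cut ending at $(t,0)$ is
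\begin{equation}\label{eq:L}
L_t(s)=f(t)\cosh(s-t)+f'(t)\sinh(s-t),\qquad\text{and}\qquad \partial_tL_t(s)=P(t)\sinh(t-s).
\end{equation}
For two solutions of the equation, with $h=w_1-w_2$ and $\bar w=\frac12(w_1+w_2)$, we have
\begin{equation}\label{eq:diff}
\mathsf T_K(w_1)-\mathsf T_K(w_2)=h\nabla(K\bar w)-(K\bar w)\nabla h\pm\nabla^\perp(hK^\perp\bar w)+\mathcal RK .
\end{equation}
Here $\mathcal R=F(w_1)-F(w_2)-\frac h2(F'(w_1)+F'(w_2))$, and $|\mathcal R|\le CN\bar w^{4/n-1}|h|^3$.

\subsection{The osculating bubble}

Realize $\mathbb H^2$ as the hyperboloid of points $X=(X_+,X_-,X_0)=(e^t\cosh y,e^{-t}\cosh y,\sinh y)$ for the form $\langle X,X\rangle=X_0^2-X_+X_-$. Set
\begin{gather*}
\psi=w^{-2/n},\qquad \varphi=v^{-2/n}=\psi/\cosh y,\qquad G=|\nabla\log\psi|,\\
B=\nabla^2\psi-\psi\,\mathrm{Id},\qquad\sigma=|\nabla\psi|^2-\psi^2+1,\qquad Z=\psi X-\nabla\psi .
\end{gather*}
Then \eqref{eq:w} reads $\psi\tr B=\frac N2\sigma$. Moreover $\mathrm dZ=-B$, $\langle Z,X\rangle=-\psi$ and $\langle Z,Z\rangle=\sigma-1$. For a bubble, $Z$ is constant and equal to its center. From $\nabla\sigma=2B\nabla\psi$ and $\dv B=\nabla\tr B$ we obtain, with $\mathcal D_m=\Delta-m\nabla\log\psi\cdot\nabla$,
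\begin{equation}\label{eq:Zsigma}
\mathcal D_NZ=-\frac{N\sigma}{2\psi^2}Z,\qquad \mathcal D_N\sigma=2|B|^2+\frac{N\sigma(1-\sigma)}{\psi^2}.
\end{equation}
An analogue of $\sigma$ is used in \cite{JLX}. After multiplication by $\cosh^2y$, these are regular elliptic equations on $\mathbb R\times\mathbb S^{N+1}_+$, axis included. Explicitly,
\begin{equation}\label{eq:Z}
e^{\mp t}Z_\pm=\psi\cosh y-\psi_y\sinh y\mp\frac{\psi_t}{\cosh y},\qquad Z_0=\psi\sinh y-\psi_y\cosh y .
\end{equation}
The functions $\eta_i=wZ_i/\psi=\frac2n\hat\eta_i\cosh^{-N/2}y$ solve $\Delta\eta=\frac N4(n-(N+2)\psi^{-2})\eta$.

Write $Z=\alpha(e^\xi,e^{-\xi},\lambda)$ and $\mu=\eta_+\eta_-=\alpha^2\psi^{-N}$. Then
\begin{equation}\label{eq:xilambda}
\dv(\mu\nabla\xi)=0,\qquad\dv(\mu\nabla\lambda)=\mu|\nabla\xi|^2\lambda .
\end{equation}
Since $\langle Z,X\rangle=-\psi$ and $\langle\mathrm dZ,X\rangle=0$,
\begin{equation}\label{eq:alpha}
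\begin{aligned}
\psi&=\alpha\bigl(\cosh y\cosh(t-\xi)-\lambda\sinh y\bigr),\\
\mathrm d\log\alpha&=\tfrac\alpha\psi\bigl(\sinh y\dd\lambda+\cosh y\sinh(t-\xi)\dd\xi\bigr).
\end{aligned}
\end{equation}
Where $G<1$, $Z$ is a multiple of the point $(\xi,\artanh\lambda)\in\mathbb H^2$. We call this point the \emph{center}. It lies at distance $\artanh G$ from $X$. Finally,
\begin{equation}\label{eq:current}
\mu\xi_t=\tfrac4{n^2}(g^2-v_t^2+gv_{tt}-g_tv_t)\cosh^{-N}y .
\end{equation}
Substituting for $v_{tt}$ from \eqref{eq:cyl} and integrating by parts in $z$, we find that the flux of $\mu\nabla\xi$ through a cut is
\[
J=\frac4{n^2}\int_0^1(g^2-v_t^2+gv_{tt}-g_tv_t)(1-z^2)^{\frac{N-1}2}\dd z=\frac{4(N-1)}{n^2}\cH .
\]
For $V\subset\Omega$ put $\mathcal E(V)=\int_V\mu(|\nabla\xi|^2+|\nabla\log\lambda|^2)$.

\begin{proposition}\label{prop:structure}
\begin{enumerate}
\item[(i)] $\cH>0$ and $\lambda>0$. The function $\xi-t$ is bounded. The function $\lambda$ is bounded on each set $\{y\ge y_0\}$, $y_0>0$, and tends to $\infty$ as $y\to0$.
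\item[(ii)] Each level set of $\xi$ is a single smooth cut, along which $\lambda$ and $\alpha$ increase toward the boundary. If $\omega$ is the stream function of $\mu\nabla\xi$, then $(\xi,\omega)$ are orthogonal coordinates ranging over $\mathbb R\times(0,J)$, and $\mathrm d\xi\dd\omega=\mu|\nabla\xi|^2\,\mathrm d\mathrm{vol}$.
\item[(iii)] $\alpha\ge1$.
\item[(iv)] $\mathcal E(\{|\xi-\xi_0|<1\})\le CJ$ for all $\xi_0$, with an absolute constant $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Test the equation for $\xi$ with $\chi=\frac12(1+\tanh\xi)$ on $\{|t|<T\}$. At $t=T$ we have $(1-\chi)\mu\le\eta_-^2$ and $\hat\eta_-=O(ze^{-T})$, and $\xi_t=O(1/z)$ by Harnack's inequality. Similar bounds hold at $t=-T$. Hence $J=\frac12\int\mu|\nabla\xi|^2\cosh^{-2}\xi$. If $J=0$, then $\xi$ is constant. On the boundary this is an ordinary differential equation, which gives $P=C\cosh^{-N}(t-\xi)$. Then $f\ge ce^{-|t|}$ by \eqref{eq:f}, while $|f|\le CP$ by the boundary Harnack inequality. So $J>0$.

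All limits of translates of $v$ have the same invariant and are therefore positive. By compactness and Hopf's lemma, $v/z$ and $e^{\mp t}\hat\eta_\pm/z$ lie between positive constants. For $\kappa>0$, the function $\hat\eta_0+\kappa(\hat\eta_++\hat\eta_-)$ is positive near the boundary and for large $|t|$. It is then positive everywhere, because \eqref{eq:hat} has a positive solution. Thus $\hat\eta_0>0$, and it is bounded below by compactness. This proves (i).

(ii) Let $\hat\eta=a_+\hat\eta_++a_-\hat\eta_-+a_0\hat\eta_0$ with $a\ne0$. By the maximum principle for $\hat\eta/\hat\eta_0$, it has no bounded nodal domain in the closed strip $0\le z\le1$. If $a_+\ne0$ and $t$ is large, then $\hat\eta$ is monotone in $z$ near $z=0$ and has the sign of $a_+$ elsewhere. If $a_+=0$, it does not change sign for large $t$. The same holds at $-\infty$. So there are at most three nodal domains: one for each end, and one along the boundary.

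If $\det B=0$ at a point of $\Omega$, then some such $\hat\eta$ vanishes there together with its gradient. At least four sectors of alternating sign meet at that point. No two of them lie in the same nodal domain, since a bounded nodal domain would then be enclosed. This is impossible, so $\det B\ne0$.

Since $\det(Z,\mathrm dZ)=\pm\psi\det B$, the map $(\xi,\lambda)$ is a local diffeomorphism. The level sets of $\xi$ are thus smooth, and they are bounded in $t$. They enclose no bounded region, so each is a single cut. Along it $\lambda$ is strictly monotone, and it tends to $\infty$ at the boundary. The assertion on $\alpha$ follows from \eqref{eq:alpha}, and the rest is clear.

(iii) For fixed $t_0$, the function $\frac12(e^{-t_0}Z_++e^{t_0}Z_-)=\alpha\cosh(\xi-t_0)$ tends to $\infty$ at the boundary and at both ends. At its minimum, \eqref{eq:Zsigma} gives $\sigma\le0$, so $\alpha^2\ge1-\sigma\ge1$ there. Hence $\alpha\cosh(\xi-t_0)\ge1$ everywhere, for every $t_0$.

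(iv) Test $\dv(\mu\nabla\log\lambda)=\mu(|\nabla\xi|^2-|\nabla\log\lambda|^2)$ with the square of a cutoff function of $\xi$, and use (ii). There are no boundary terms, since $\mu\nabla\log\lambda=O(y)$.
\end{proof}

\section{Estimates uniform in the dimension}\label{sec:unif}

\subsection{The gradient estimate}

\begin{lemma}\label{lem:grad}
There is $C_0$ such that, for large $N$, the formula $\cosh r=(1+C_0/N)\psi$ defines a positive function $r$, and
\begin{equation}\label{eq:grad}
|\nabla r|^2\le1+\frac C{Ny^2},\qquad\sigma\le\frac{C\psi^2}{Ny^2}.
\end{equation}
In particular $w\asymp e^{-E(r)}$ and $G=|\nabla r|\tanh r$.
\end{lemma}

\begin{proof}
We use the cutoff method of Cheng--Yau \cite{CY}. Let $S=\sigma/\psi^2=G^2-1+\psi^{-2}$ and $\mathcal D=\mathcal D_{N-4}$. By \eqref{eq:Zsigma} and $2|B|^2\ge(\tr B)^2$,
\[
\mathcal DS\ge(N-4+nG^2)S+\tfrac{N(N-4)}4S^2,\qquad\mathcal D\psi^{-2}=\psi^{-2}\bigl((2N-2)G^2-NS-4\bigr).
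\]
On a ball of radius $\rho$ let $\chi=1-R^2/\rho^2$, where $R$ is the distance to its center.

Consider first $V=S+\psi^{-2}-1=2S-G^2$. Where $V>0$ we have $V,G^2\le2S$ and $\psi^{-2}\le1+S$, so $\mathcal DV\ge N^2S^2/5-5$. Take $\rho=\varepsilon/2$. At a positive maximum of $\chi^2V$,
\[
N^2S^2\le C\bigl(1+NS\chi^{-2}+(NS)^{3/2}\chi^{-1}\bigr).
\]
Hence $2(\psi^{-2}-1)\le V\le C/N$ for $y\ge\varepsilon$. Since $v_z>0$, it follows that $\psi^{-2}\le1+C/N$ everywhere.

Next let $\Lambda=1-\psi^{-2}+C_1/N$, with $C_1\ge100$ so large that $\Lambda\ge0.9\,C_1/N$. Then $|\nabla\log\Lambda|\le NG$. Where $Q=S/\Lambda$ is positive,
\[
\mathcal DQ+2\nabla\log\Lambda\cdot\nabla Q\ge Q\Bigl(\frac N2+\frac{nG^2}\Lambda+\frac{N^2}5\Lambda Q\Bigr).
\]
Take $\rho$ equal to half the height of the center of the ball. At a positive maximum of $\chi^2Q$, the last bracket is at most $C((\rho\chi)^{-2}+(1+NG)(\rho\chi)^{-1})$. Young's inequality and $N\Lambda\ge1$ give $\chi^2Q\le C/(N\rho^2)$. So $S\le C\Lambda/(Ny^2)$. This implies $|\nabla\psi|^2\le(1+C/(Ny^2))(\psi^2-1+C/N)$, and \eqref{eq:grad} follows.
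\end{proof}

Put $k=\sqrt N+N\tanh r$. The potentials in the equations for $w$ and $\eta_i$ are $O(k^2)$. Standard estimates on balls of radius $c/k$ give
\begin{equation}\label{eq:local}
|\nabla^jw|\le C_jk^jw,\qquad|\nabla\log\eta_i|\le Ck\qquad(y\ge\varepsilon).
\end{equation}
For $y\le\varepsilon$, evaluate $k$ at $(t,\varepsilon)$. By \eqref{eq:grad}, the potentials are $O(k^2+N\log^2(\varepsilon/y))$. After rescaling a half-ball of radius $1/k$, they are bounded in every $L^q$. The interior and boundary Harnack inequalities, and the equations for $w_t$ and $w_{tt}$, then give $|\nabla\log w|+|\nabla\log\eta_i|\le C(k+1/y)$ and
\begin{equation}\label{eq:bdry}
e^{-Ck\varepsilon}\le\frac{\varepsilon\,w(t,y)}{y\,w(t,\varepsilon)}\le e^{Ck\varepsilon},\qquad k|w_t|+|w_{tt}|\le Ck^2w,\qquad|w_{ty}|\le Ck(k+1/y)w .
\end{equation}
With \eqref{eq:current}, these bounds yield
\begin{equation}\label{eq:layer}
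|\mu\xi_t|\le C(1+k^2/N)w^2\qquad(y\le1).
\end{equation}
The quotients $\eta_i/\eta_j$ solve equations without a term of order zero. Hence, at the center of a ball $B_\rho$ with $\rho=c/(k+1/y)$,
\begin{equation}\label{eq:point}
\mu\bigl(|\nabla\xi|^2+|\nabla\log\lambda|^2\bigr)\le C\rho^{-2}\mathcal E(B_\rho)\le C\rho^{-2}J,\qquad\mu|\nabla\xi|^2\le C\rho^{-2}J\operatorname*{osc}_{B_\rho}\xi .
\end{equation}

\subsection{Scales and first consequences}

From now on we consider a sequence of solutions with $N\to\infty$, and pass to subsequences freely. Define $\tau=\cH/\sqrt N$ and $\tau_1=\min(\tau,1)$. Define lengths $D$ and $y_*$ by
\[
e^{-2E(D/2)}=\tau_1,\qquad e^{-2E(y_*)}=\tau_1/N,
\]
and put
\[
\delta=\min(y_*,1),\qquad M=N\delta^2\ge c\log N,\qquad\ell=\delta M^{-1/4}.
\]
Thus $\varepsilon\ll\ell\ll\delta$. We write $a\lesssim b$ for $a\le e^{o(M)}b$, and $a\approx b$ if also $b\lesssim a$. All such estimates are uniform in $t$. For example, $\delta\approx\varepsilon$, $\cH\approx\tau/\delta$ and $J\approx\tau\delta$. For $s\asymp y_*$, increasing $s$ by $\kappa\delta$ increases $E(s)$ by an amount comparable to $\kappa M$. There are two cases:
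\[
\text{Case I: }\ \log(1/\tau_1)=o(\log N);\qquad\qquad\text{Case II: }\ \log(1/\tau)\ge c\log N .
\]
In Case I, $M\asymp\log N$ and $D=o(\delta)$. In Case II, $D\asymp y_*$. If $M/\log N\to\infty$, then $D=2y_*+o(\delta)$.

The \emph{core} is $\cK=\{w\ge e^{-3}\}$. On it $r=O(\varepsilon)$. Off it $F''(w)\ge n/2$, so the comparison principle holds.

\begin{lemma}\label{lem:dist}
$r\ge(1-o(1))\dist(\cdot,\cK)-o(\delta)$.
\end{lemma}

\begin{proof}
Let $d=\dist(X,\cK)$ and $R=\dist(X,\cdot)$, and put $s=d-(R^2+\kappa^2\delta^2)^{1/2}$. On $\{s>0\}$, the function $b=e^{-3-(1-\kappa)E(s)}$ satisfies
\[
\frac{\Delta b}b\le(1-\kappa)^2E'(s)^2+\frac{CE'(s)}{\kappa\delta}\le n+(1-\tfrac32\kappa)E'(s)^2\le\frac{F'(b)}b,
\]
because $\delta^{-2}=o(N)$. Hence $w(X)\le b(X)$. Now let $\kappa\to0$.
\end{proof}

\begin{lemma}\label{lem:low}
If $|\psi_t|\le\psi/2$ and $k\le CN\delta$ at $(t_0,\varepsilon)$, then
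\[
w(t_0,\varepsilon)^2\lesssim\mathcal E\bigl(\{|t-t_0|<\varepsilon,\ y<2\varepsilon,\ |\xi-t_0|<3\}\bigr).
\]
Consequently $\sup_tw(t,\varepsilon)^2\lesssim\tau\delta$.
\end{lemma}

\begin{proof}
Put $w_0=w(t_0,\varepsilon)$, and suppose that the energy is at most $e^{-\kappa M}w_0^2$. By \eqref{eq:Z}, $|\xi-t_0|\le1$ and $\lambda\le C\delta$ at $(t_0,\varepsilon)$. Move down the vertical line as long as $\xi$ and $\log\lambda$ have changed by at most $1$. Then $\alpha\asymp\psi$ by \eqref{eq:alpha}, so $\mu\asymp w^2$ and $|\partial_y\log w|\le CN\delta$. Hence $w\ge e^{-C\sqrt M}w_0$. By \eqref{eq:point}, $\xi$ and $\log\lambda$ change by $o(1)$ before we reach $y=\varepsilon e^{-\kappa M}$. So $w\gtrsim w_0$ at that height, contrary to \eqref{eq:bdry}.

For the consequence, pass to a limit of translates in which the supremum is attained, so that $\psi_t=0$ at that point. If $r\ge y_*$ there, there is nothing to prove. Otherwise use the first part and Proposition \ref{prop:structure}(iv).
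\end{proof}

\section{Location of the solution}\label{sec:loc}

\begin{proposition}\label{prop:loc}
We have $\tau\lesssim1$. Every point of $\cK$ has height $y_*+o(\delta)$. Every vertical line passes within distance $D/2+o(\delta)$ of $\cK$.
\end{proposition}

\subsection{Two lemmas}

Let $\Sigma=\{\ell\le y\le2\ell\}$ and $\Theta_{t_0}=\lambda/\cosh(\xi-t_0)$. Since $\alpha\ge1$, \eqref{eq:alpha} gives
\begin{equation}\label{eq:axis}
\Theta_{t_0}\ge1-\varphi\qquad\text{at the axis point }(t_0,\infty).
\end{equation}

\begin{lemma}\label{lem:height}
Suppose that $\lambda_0\ge c\delta$ and that $\Theta_{t_0}\ge\lambda_0+c\delta$ at some point of the axis. Then $\Sigma$ contains a point at which $\Theta_{t_0}>\lambda_0$ and $r\le y_*+o(\delta)$.
\end{lemma}

\begin{proof}
Write $\Theta=\Theta_{t_0}=\eta_0/\eta_b$, where $\eta_b=\frac12(e^{-t_0}\eta_++e^{t_0}\eta_-)$. Then $\dv(\eta_b^2\nabla\Theta)=0$. Suppose that $r\ge y_*+\kappa\delta$ on $O=\Sigma\cap\{\Theta>\lambda_0\}$. Since $\eta_0\le Cw(y+G)$, we have on $O$
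\begin{equation}\label{eq:O}
(1+k^2/N)w^2+\delta^{-2}\eta_0^2\le e^{-cM}\tau_1/N .
\end{equation}

We also need decay in $t$. At a point of $O$ with $t>t_0$, we have $e^{-t}\eta_+/w\le C\delta^{-1}e^{t_0-t}=:e^{-s}$. If $s$ is large, this quotient stays below $1/4$ on a horizontal segment of length $cs/N$ to the left, by \eqref{eq:local}. On that segment $\psi_t\ge\psi/2$ by \eqref{eq:Z}. So $w\le e^{-cs}\sup_\Sigma w$ at the given point. The case $t<t_0$ is symmetric. Moreover $\sup_\Sigma w^2\le e^{CM}\tau_1/N$. This is trivial for bounded $y_*$ and follows from Lemma \ref{lem:low} otherwise. Hence the part of $O$ where $|t-t_0|\ge CM$ is negligible, and $\int_O\eta_0^2\le e^{-cM}\delta^3\tau_1/N$.

Let $\chi(y)$ increase linearly from $0$ to $1$ on $[\ell,2\ell]$, and let $\Xi=\chi(\Theta-\lambda_0)_+$. Its support is bounded in $t$. The Caccioppoli identity and Proposition \ref{prop:structure}(ii) give
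\[
\iint\cosh^2(\xi-t_0)\,\Xi_\xi^2\dd\xi\dd\omega\le\int\eta_b^2|\nabla\Xi|^2\le\ell^{-2}\int_O\eta_0^2\le e^{-cM}\delta^2J .
\]
Hence $\int\Xi^2\dd\omega\le e^{-cM}\delta^2J$ on every level curve of $\xi$.

By the strong maximum principle for $\xi$, the given axis point is a limit point of one of these curves. On that curve $\Theta\ge\lambda_0+c\delta$, since $\lambda$ increases. Up to its first point $X_1$ of height $2\ell$, the curve therefore carries flux at most $e^{-cM}J$. The remaining flux equals the flux through the vertical segment below $X_1\in O$. By \eqref{eq:layer} and \eqref{eq:O}, this too is at most $e^{-cM}J$. But the total flux is $J$.
\end{proof}

\begin{lemma}\label{lem:sep}
In Case II, suppose that all heights in $\cK$ lie in $[y_*-o(\delta),y_*+C\delta]$. Then there are local maximum points $X_j$ of $w$, at mutual distances at least $D-o(\delta)$, such that $\cK\subset\bigcup B(X_j,C\varepsilon)$. In normal coordinates at $X_j$ dilated by $\sqrt n$, we have $w\to e^{-|x|^2/4}$ in $C^2_{\mathrm{loc}}(\mathbb R^2)$. If $y_*\to\infty$, then also $r\ge\dist(\cdot,\cK)-o(1)$.
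\end{lemma}

\begin{proof}
Join two points of $\cK$ at distance $D'\le D-\kappa\delta$ by a geodesic segment. Its height is at least $c\delta$. At distance $R$ from the nearer endpoint we have $r\le R+o(\delta)$. By \eqref{eq:point}, wherever $\lambda+|\xi-t|\le C\delta$,
\begin{equation}\label{eq:slow}
|\nabla\xi|+|\nabla\lambda|\lesssim(\tau/\mu)^{1/2}=(\tau\psi^n)^{1/2}\psi/\alpha .
\end{equation}
If $y_*$ is bounded, this condition holds along the segment, and the right side is at most $e^{-cM}$ because $\alpha\ge1$. The centers at the two endpoints are then $o(\varepsilon)$ apart, so $D'\le C\varepsilon$.

If $y_*\to\infty$, then $\cosh y\asymp e^{y_*-R}$ and $\tau\psi^n\le e^{-cN(y_*-R)}$ along the segment, and $\alpha\asymp e^{y_*}$ at its endpoints. By \eqref{eq:slow}, \eqref{eq:alpha} and a continuity argument, $\xi$, $\lambda$ and $\log\alpha$ vary along it by at most $e^{-cN(y_*-D'/2)}$. Comparing the two centers gives $e^{D'/2}\le C+Ce^{y_*}e^{-cN(y_*-D'/2)}$. So $D'\le C$. The variation is then at most $e^{-cNy_*}$, and again $D'\le C\varepsilon$.

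The same bounds show that $B=-\mathrm dZ\to0$ within any distance $O(\varepsilon)$ of $\cK$. There $\sigma=o(1/N)$, so $\psi=\cosh R+o(1/N)$, where $R$ is the distance to a suitable point. This gives the points $X_j$ and the Gaussian limit.

Finally let $y_*\to\infty$. The $t$ coordinates of the $X_j$ are separated by a constant. Let $R_j=\dist(\cdot,X_j)$ and $b_j=e^{-E(R_j-\kappa)}$. On $\{R_j>\kappa\}$ we have
\[
-\Delta b_j+\tfrac{n(n-2)}4b_j\ge\tfrac{nN}4(1-\tfrac2N)b_j^{1+4/n}.
\]
At each point, all but boundedly many of the $b_j$ are dominated by a geometric series. Hence $(\sum b_j)^{1+4/n}\le(1+C/N)\sum b_j^{1+4/n}$. So $c_1\sum b_j$ is a supersolution for a small constant $c_1$. It dominates $w$ on the circles $R_j=\kappa$ by Lemma \ref{lem:dist}, hence also outside them. Let $\kappa\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:loc} for bounded $y_*$}

\emph{Step 1. A first upper bound.} Let $(t_0,y_0)\in\cK$ with $y_0\ge\varepsilon$. Integrating \eqref{eq:grad} upward gives $\varphi(t_0,\infty)\le e^{-y_0+C\varepsilon}$. At points of $\Sigma$ with $r\le C\delta$, the center lies within distance $r+o(\delta)$, so
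\begin{equation}\label{eq:lamlow}
\Theta_{t_0}\le\lambda\le\tanh r+o(\delta).
\end{equation}
Lemma \ref{lem:height} therefore gives $\Theta_{t_0}\le\tanh y_*+o(\delta)$ on the axis. By \eqref{eq:axis},
\[
1-e^{-y_0}\le\tanh y_*+o(\delta).
\]
Thus $y_0\le Cy_*$, and $y_0\le y_*+o(\delta)$ if $y_*\to0$.

\emph{Step 2. Vertical lines.} Compute $\cH$ on a vertical line. Use \eqref{eq:local} and \eqref{eq:bdry}, and use Lemma \ref{lem:dist} above height $Cy_*$. The result is $\tau\lesssim\sup_yw(t,y)^2+e^{-M}\tau_1$. Hence $\tau\lesssim1$, and the line contains a point with $r\le D/2+o(\delta)$. Lemma \ref{lem:dist} gives the last assertion of the proposition. In particular $r\le C\delta$ on $\Sigma$.

\emph{Step 3. The sharp upper bound when $y_*\ge c$.} By \eqref{eq:grad}, $\sigma\le o(1)$ on $\{y=\ell\}$. The function $\sigma$ is bounded above this line, and $\mathcal D_N\sigma\ge N\sigma/\psi^2$. So $\sigma\le o(1)$ there. At $(t_0,\infty)$ we obtain from \eqref{eq:alpha} and $\alpha^2(1-\lambda^2)=1-\sigma$ that
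\[
\varphi^2\ge(1-\sigma)\frac{1-\Theta_{t_0}}{1+\Theta_{t_0}}\ge e^{-2y_*}-o(1).
\]
Hence $y_0\le y_*+o(1)$.

\emph{Step 4. The lower bound.} Let $(t_1,y_1)\in\cK$. By \eqref{eq:grad} and Lemma \ref{lem:low}, $e^{-2E(y_1)}\lesssim\tau\delta$. This suffices if $M/\log N\to\infty$. So let $M\asymp\log N$. Then the inequality gives $y_1\ge c\delta$.

On the level curve of $\xi$ through $(t_1,\ell)$, we have $\lambda\le y_1+o(\delta)$ between the axis and that point, by \eqref{eq:lamlow}. This part carries flux $(1-o(1))J$, because the flux below the point is $\lesssim\tau\delta^2$ by \eqref{eq:layer} and Lemma \ref{lem:low}.

Let $(t_2,y_2)\in\cK$ with $|t_2-t_1|\le1/M$. By \eqref{eq:axis} and Step 1, $\lambda\ge y_2-o(\delta)$ on the whole level curve issuing from $(t_2,\infty)$. On both curves $\xi=t_1+o(1)$. For the second curve this follows from \eqref{eq:alpha}, since $\varphi\le1$, $\alpha\ge1$ and $\lambda\le C\delta$ at $(t_2,\infty)$. By Proposition \ref{prop:structure}(iv), $\iint|\partial_\xi\log\lambda|^2\dd\xi\dd\omega\le CJ$ between the curves. The Cauchy--Schwarz inequality now gives $y_2\le y_1+o(\delta)$.

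By Step 2 there are at least $c/(M\delta)$ such points with $\delta$-separated $t$ coordinates. Lemma \ref{lem:low} applies below each of them, because $G\le C\delta$ there. Adding the energies gives $\delta^{-1}e^{-2E(y_1)}\lesssim\tau\delta$. Since $\tau\delta^2\approx\tau_1/N$, we conclude that $y_1\ge y_*-o(\delta)$. \qed

\subsection{Proof of Proposition \ref{prop:loc} when $y_*\to\infty$}

Now $\delta=1$, $M=N$ and $\tau=\tau_1$. By Lemma \ref{lem:low} and \eqref{eq:grad},
\begin{equation}\label{eq:rlow}
r\ge y_*-y-o(1).
\end{equation}
This is the lower bound for the heights.

\emph{Step 1. At points of $\Sigma$ with $r\le y_*+o(1)$, we have $\xi-t=o(1)$ and $\lambda\le1+o(1)$.}
Call a point with $y\le\kappa^2$ thick if $r\le y_*-\kappa^3$ there. From a thick point move horizontally in the direction in which $\psi$ decreases. By \eqref{eq:rlow}, within distance $2\kappa$ we reach a point where $|\psi_t|\le\kappa\psi$, and hence $|\xi-t|\le C\kappa$. Now go back. As long as $|\xi-t|\le1$, we have $\mu\asymp w^2$ by \eqref{eq:Z}, and so $\nabla\xi=o(1)$ by \eqref{eq:point}. Thus $|\xi-t|\le C_2\kappa$ at all thick points.

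Let $(t_0,y_0)\in\Sigma$, and put $t_1=t_0-(C_2+1)\kappa$. On the box $|t-t_0|\le\kappa^2$, $0\le y\le\kappa^2$, consider $\eta=e^{t_1}\eta_--e^{-t_1}\eta_+$. It is negative at thick points, so $\eta\le e^{\kappa^3N}\sqrt\tau$ on the box. It vanishes on $y=0$, and the potential in its equation is at least $cN^2$. Hence $\eta(t_0,y_0)\le e^{-c\kappa^2N}\sqrt\tau$. If $r\le y_*+o(1)$ at this point, the last quantity is $o(w)$, and so $\xi\ge t_1-o(1)$. The upper bound for $\xi$ is symmetric. Letting $\kappa\to0$ gives $\xi-t=o(1)$. Then $\alpha\asymp\psi$, and $\lambda^2-1\le\sigma/\alpha^2=o(1)$.

Together with \eqref{eq:axis} and Lemma \ref{lem:height}, this proves, for small fixed $\kappa$:
\begin{equation}\label{eq:contact}
\varphi(t_0,\infty)\le\kappa\ \Longrightarrow\ r\le y_*+o(1)\text{ at a point of $\Sigma$ with }|t-t_0|\le C\sqrt\kappa .
\end{equation}

\emph{Step 2. $r\le y_*+C$ on $\Sigma$.} Fix $t_0$ and a small $\kappa$. If $\varphi\le\kappa$ somewhere on the axis with $|t-t_0|\le2$, use \eqref{eq:contact} and \eqref{eq:grad}. Otherwise $\varphi\ge\kappa$ on that whole slab, so $0\le-\Delta_{\mathbb R^N}u\le CN^2|x|^{-2}u$ there. Harnack's inequality then holds on interior balls with constant $C^N$. Indeed, after scaling, $u$ is superharmonic and $u(x)\cosh(CNs)$ is subharmonic in $\mathbb R^{N+1}$, and we may use the two mean value inequalities. Since $v_z>0$, we get $\cH\le C^Nw(t_0,1)^2$. This gives the claim.

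\emph{Step 3. Heights.} Let $(t_0,y_0)\in\cK$. Follow the level curve of $\xi$ from it toward the boundary, up to a point $(t,\ell)$. Along the way $Z_\pm$ increase, so \eqref{eq:Z} gives
\begin{equation}\label{eq:visible}
\psi(t,\ell)\ge(1-o(1))\cosh y_0\cosh(t-t_0).
\end{equation}
By Step 2, $y_0\le y_*+C$ and $|t-t_0|\le C$. So Lemma \ref{lem:sep} applies. Since $\varphi(t_0,\infty)\to0$, \eqref{eq:contact} and Lemma \ref{lem:sep} provide a point of $\cK$ within distance $y_*+o(1)$ of $(t_0,0)$. By \eqref{eq:rlow}, this point is $(t_0+o(1),y_*+o(1))$. Then \eqref{eq:grad} gives $\psi(t,\ell)\le(1+o(1))\cosh y_*\cosh(t-t_0)$. Comparison with \eqref{eq:visible} yields $y_0\le y_*+o(1)$.

Finally, if a vertical line stayed at distance at least $y_*+\kappa$ from $\cK$, then $r\ge y_*+\max(\kappa/2,y-C)$ on it. This would give $\cH\le e^{-cN}\tau$, which is false. \qed

\section{Uniqueness for ridges}\label{sec:ridge}

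\begin{proposition}\label{prop:I}
Let $w,\tilde w$ be in Case I, with $\tilde w$ bumpy or stationary. Suppose that $\cH(w)=\cH(\tilde w)$, or that $\tilde w$ is stationary and $\cH(w)\ge\cH(\tilde w)$. Then $w$ is a translate of $\tilde w$ for large $N$.
\end{proposition}

In this section $\lesssim$ allows a factor $N^{o(1)}$. We use the variables $(s,\zeta)=\sqrt n\,(t,y)$, and $\nabla,\Delta$ are Euclidean in these variables. The quantities $f$, $f'=\mathrm df/\mathrm dt$, $P$ and $\cH$ keep their meaning. Tildes refer to $\tilde w$.

\subsection{Separation of variables}

Let $\zeta_*=\sqrt{2\log N}$. By Proposition \ref{prop:loc} and Lemmas \ref{lem:grad} and \ref{lem:dist},
\[
w\approx e^{-(\zeta-\zeta_*)^2/4}\qquad(1\le\zeta\le3\zeta_*),
\]
and $w$ decays rapidly for larger $\zeta$. Let $S_1$ and $S_2$ be the bands $|\zeta-\zeta_*|\le\zeta_*/10$ and $|\zeta-\zeta_*|\le\zeta_*/20$. In the integrals over vertical lines below, the part outside $S_2$ gains a factor $N^{-c}$.

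On $S_1$ we have $w\gtrsim N^{-1/200}$. The function $l=\log w$ and its derivatives are $\lesssim1$ there, and
\begin{equation}\label{eq:log}
\Delta l+|\nabla l|^2+l+1=\mathcal N(\zeta,l,\nabla l,\nabla^2l).
\end{equation}
Here $\mathcal N$ is a smooth function which is $\lesssim1/N$ together with its derivatives. Put $Y=\zeta+2l_\zeta$. By \eqref{eq:Z}, $\sqrt n\lambda-Y$ and its derivatives are $\lesssim1/N$. Since $J\approx N^{-1/2}$, \eqref{eq:point} and \eqref{eq:xilambda} give
\begin{equation}\label{eq:Y}
|\nabla^jY|\le N^{-1/5}\quad\text{on }S_1,\qquad1\le j\le4 .
\end{equation}
On an interval of length $N^{o(1)}$, let $Y_0$ be a value of $Y$ and put $m(s)=l(s,Y_0)$. Then, up to errors $O(N^{-c_0})$ with a fixed $c_0>0$,
\begin{equation}\label{eq:profile}
l=m-\tfrac14(\zeta-Y_0)^2,\qquad m''+m'^2+m+\tfrac12=0,\qquad\cH=\sqrt{\tfrac{\pi n}2}\,I(m,m'),
\end{equation}
where $I(m,p)=-e^{2m}(m+p^2)$ and the last error is relative. The function $I$ is a first integral of this ordinary differential equation. Its only critical point is the nondegenerate maximum $(-\frac12,0)$, and its other positive level sets are closed orbits.

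The least period of a bumpy $\tilde w$ is at most $2\log N$. Indeed, $\tilde w_s$ has one sign on a half period, so the linearized operator is nonnegative there. Testing it with $\tilde w\chi(s)$ gives $\int\tilde w^{2N/n}\chi^2\le C\int\tilde w^2\chi'^2$. Suppose that $\chi$ could be a standard bump of length $\log N$. Then the left side would be at least $c$, by Proposition \ref{prop:loc}, and the right side would be $O(\zeta_*/\log N)$.

Choose a period $L\in[\log^3N,2\log^3N]$ of $\tilde w$, and put
\[
A=\sup_{s_0}\ \inf_{\vartheta}\ \sup_{|s-s_0|\le L,\ \zeta>0}|w(s,\zeta)-\tilde w(s+\vartheta,\zeta)| .
\]
By unique continuation it suffices to prove $A=0$. Suppose that $A>0$.

Fix $s_0$. By periodicity we can translate $\tilde w$ so that $h=w-\tilde w$ is $O(A)$ for $|s-s_0|\le10L$. Off the cores, the potential in the equation for $h$ is at least $\frac12$, and for $\zeta\le4\zeta_*$ it is at least $\frac14(\zeta-\zeta_*)^2-o(\log N)$. The maximum principle and elliptic estimates give, for $|s-s_0|\le9L$,
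\begin{equation}\label{eq:hI}
|\nabla^jh|\lesssim Ae^{-(\zeta-\zeta_*)^2/4}\quad(j\le2,\ \zeta\le3\zeta_*),\qquad|P-\tilde P|+|f-\tilde f|\lesssim A .
\end{equation}
Let $\Phi(t)$ and $\Pi(t)$ be the averages of $f-\tilde f$ and $P-\tilde P$ over $[t,t+L/\sqrt n]$. They do not depend on the translate of $\tilde w$. By \eqref{eq:f},
\begin{equation}\label{eq:Phi}
\Phi-\Phi''=\Pi\quad\text{on }\mathbb R .
\end{equation}
As $s_0$ is arbitrary, $|\Pi|\lesssim A$ everywhere, and so $|\Phi'|\lesssim A$. With \eqref{eq:hI} and \eqref{eq:f} this gives $|f'-\tilde f'|\lesssim A$ for $|s-s_0|\le9L$.

\begin{lemma}\label{lem:sepdiff}
After decreasing $c_0$, there are a number $\beta$ and a function $\rho(s)$, both $\lesssim A$ in absolute value, such that on $S_2\cap\{|s-s_0|\le5L\}$
\begin{equation}\label{eq:sepdiff}
l-\tilde l=\rho+\tfrac12\beta(\zeta-\tilde Y_0)-\tfrac14\beta^2+O(N^{-c_0}A)\quad\text{in }C^2,
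\end{equation}
and $\rho''+(m'+\tilde m')\rho'+\rho=O(N^{-c_0}A)$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:log} twice gives $(\Delta+2\nabla l\cdot\nabla-1)Y_\zeta=-|\nabla Y|^2+2\partial_\zeta^2\mathcal N$. Subtract the equation for $\tilde Y$, and use \eqref{eq:Y} and \eqref{eq:hI}. Then $V=Y-\tilde Y$ satisfies
\[
(\Delta+2\nabla l\cdot\nabla-1)V_\zeta=O(N^{-1/6}A),\qquad|V_\zeta|\lesssim A\qquad\text{on }S_1 .
\]
The functions $1$, $e^{(\zeta-Y_0)^2/8}$ and $\cosh((s-s_0)/\log N)$ are supersolutions. Hence $V_\zeta$ and its derivatives are $O(N^{-c}A)$ on $S_2\cap\{|s-s_0|\le6L\}$.

By \eqref{eq:f} and an integration by parts, $f'=\frac{\sqrt n}4\int_{S_2}w^2Y_s\dd\zeta$ plus a remainder. The remainders for $w$ and $\tilde w$ differ by $O(\sqrt nN^{-c}A)$. Since $|f'-\tilde f'|\lesssim A$, we obtain $\int_{S_2}w^2V_s\dd\zeta=O(N^{-c}A)$, and so $V_s=O(N^{-c}A)$. Thus $V=\beta+O(N^{-c}A)$ for a constant $\beta$. Its equation gives the same bound for higher derivatives. Integration in $\zeta$ yields \eqref{eq:sepdiff}, and \eqref{eq:log} then yields the equation for $\rho$.
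\end{proof}

Let $\epsilon=\sup|\tilde w_s|$ and $p=\tilde m'$. The same proof applies to the pair $\tilde w(\cdot+\vartheta,\cdot)$, $\tilde w$, with $\epsilon|\vartheta|$ in place of $A$. In that case $V$ has mean zero over a period, so $\beta$ is negligible. Letting $\vartheta\to0$, we obtain \eqref{eq:hI} for $\tilde w_s$ with $\epsilon$ in place of $A$, and
\begin{equation}\label{eq:p}
\tilde l_s=p+O(N^{-c_0}\epsilon)\ \text{ in }C^2(S_2),\qquad p''+2pp'+p=O(N^{-c_0}\epsilon),\qquad\sup|p|\approx\epsilon .
\end{equation}

\subsection{The phase and the height}

\begin{lemma}\label{lem:phase}
There is $\vartheta$ such that, in $C^1(S_2\cap\{|s-s_0|\le5L\})$,
\[
l(s,\zeta)=\tilde l(s+\vartheta,\zeta-\beta)+O(N^{-c}A).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Y}, the terms containing $\beta$ in \eqref{eq:sepdiff} account for the shift in $\zeta$. It remains to absorb $\rho$ by a shift in $s$. Put $\nu=N^{-c_0}$.

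\emph{Suppose that $A\ge\nu^{1/10}$.} By \eqref{eq:profile}, $I(m,m')$ and $I(\tilde m,\tilde m')$ stay within $C\nu$ of one value $I_0\gtrsim1$. This also holds when $\cH(w)>\cH(\tilde w)$, since a stationary $\tilde w$ has $I=\max I+O(\nu)$. If $\max I-I_0\le\nu^{1/2}$, both phase curves stay within $C\nu^{1/4}$ of the equilibrium. Otherwise $|\nabla I|$ and the phase speed are $\gtrsim\nu^{1/4}$ on the orbit $I=I_0$. Both curves then stay within distance $\lesssim\nu^{3/4}$ of this orbit, and traverse it with relative speed error $\lesssim\nu^{1/2}$. In either case they differ, after a shift, by $\lesssim\nu^{1/4}\le\nu^{1/10}A$. Since $\rho=m-\tilde m+O(\nu)$, the lemma follows.

\emph{Suppose that $A\le\nu^{1/10}$.} Integrate \eqref{eq:diff} with $K=\partial_t$ over a vertical line, and insert \eqref{eq:sepdiff} and \eqref{eq:p}. The term linear in $\beta$ is odd about $\tilde Y_0$, and the term $\mathcal R$ is cubic. We get
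\begin{equation}\label{eq:wr}
\rho\,(p'+\tfrac12\rho'')-\rho'(p+\tfrac12\rho')=\gamma+O\bigl(\nu^{1/11}A(A+\epsilon)\bigr),
\end{equation}
where $\gamma(s)$ is a positive multiple of $\cH(w)-\cH(\tilde w)$. So either $\gamma=0$, or $\gamma>0$ and $p=0$.

If $\epsilon\ge\nu^{1/100}$, then $|(p,p')|\gtrsim\epsilon$ everywhere, because $I$ is almost conserved. By \eqref{eq:wr}, $(\rho,\rho')=\vartheta(s)(p,p')+O(\nu^{1/20}A)$, where $\vartheta(s)$ is the coefficient of the orthogonal projection. The functions $\rho$ and $p$ solve the same linear equation up to the errors above, so $\vartheta'=O(\nu^{1/30}A)$. Also $\vartheta^2\lesssim A^2/\epsilon^2\le\nu^{1/20}A$. Hence the shift by $\vartheta(s_0)$ works.

If $\epsilon\le\nu^{1/100}$, both functions solve the harmonic oscillator equation up to small errors. Thus
\[
\rho=\operatorname{Re}(ae^{is})+O(N^{-c}A),\qquad p=\operatorname{Re}(ibe^{is})+O(N^{-c}\epsilon),\qquad|b|\approx\epsilon .
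\]
The left side of \eqref{eq:wr} is then $\frac12(|b|^2-|a+b|^2)+O(N^{-c}A(A+\epsilon))$. In both alternatives for $\gamma$ we conclude that $\bigl||a+b|-|b|\bigr|\le N^{-c}A$, with a smaller $c$. Choose $\vartheta\in[-\pi,\pi]$ with $a+b=be^{i\vartheta}+O(N^{-c}A)$. Then $\epsilon|\vartheta|\lesssim A$, and integration of \eqref{eq:p} shows that this shift works.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:I}]
Replace $\tilde w$ by the translate in Lemma \ref{lem:phase}. The two translates differ by $\lesssim A$ on $S_2$, hence everywhere by the maximum principle. So \eqref{eq:hI} still holds. For $|s-s_0|\le5L$ we have $|h|\le C|\beta|+N^{-c}A$, by Lemma \ref{lem:phase} on $S_2$ and by \eqref{eq:hI} and the maximum principle outside. Thus $A\le C\sup_{s_0}|\beta(s_0)|$.

Inserting Lemma \ref{lem:phase} in the definition of $f$ gives
\[
\Phi(s_0/\sqrt n)=\beta(s_0)\,\cH(\tilde w)/\sqrt n+O(N^{-c}A),\qquad\cH(\tilde w)/\sqrt n\approx1 .
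\]
So $\sup|\Phi|\gtrsim A$. Suppose that $\sup|\Phi|=\sup\Phi$; the other sign is symmetric. Choose $s_0$ so that $\Phi\ge\frac12\sup\Phi$ and $\Phi''\le\frac12\Phi$ at $s_0/\sqrt n$. At this point $\beta\gtrsim A$, and $\Pi\gtrsim A$ by \eqref{eq:Phi}.

Near the line $\zeta=\frac{39}{40}\zeta_*$ we have $\tilde l_\zeta\ge1$. By Lemma \ref{lem:phase}, $w<\tilde w$ on this line for $|s-s_0|\le5L$. The maximum principle below the line gives $w-\tilde w\le N^{-20}A\zeta$ for $|s-s_0|\le2L$. Hence $P\le\tilde P+N^{-10}A$ there, and $\Pi\le N^{-10}A$. This is a contradiction.
\end{proof}

\section{Uniqueness for chains}\label{sec:chain}

\begin{proposition}\label{prop:II}
Let $w,\tilde w$ be in Case II, with $\cH(w)=\cH(\tilde w)$ and $\tilde w$ bumpy. Then $w$ is a translate of $\tilde w$ for large $N$.
\end{proposition}

Define $T_*\asymp\delta$ by $\sinh(D/2)=\cosh y_*\sinh(T_*/2)$. Since $D\le2y_*$, we have $T_*<2$. By Proposition \ref{prop:loc} and Lemma \ref{lem:sep}, the peaks $X_j=(t_j,y_j)$, $j\in\mathbb Z$, satisfy
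\[
y_j=y_*+o(\delta),\qquad T_j:=t_{j+1}-t_j=T_*+o(\delta).
\]
Being bumpy, $\tilde w$ has one peak per period. We place its peaks at $\tilde X_j=(j\tilde T,\tilde y)$. Put
\[
A=\sup_j\bigl(|y_j-\tilde y|+|T_j-\tilde T|\bigr),\qquad a=A/\delta=o(1),
\]
and
\[
R_j=\dist(\cdot,X_j),\qquad U_j=e^{-E(R_j)},\qquad U=\max_jU_j,\qquad w_*=\sqrt\tau=e^{-E(D/2)} .
\]
We write $h\preceq b$ for $|h|\le e^{o(M)}(1+w_*/U)^{o(1)}b$. By Lemmas \ref{lem:grad}, \ref{lem:dist} and \ref{lem:sep}, $w\preceq U$ everywhere and $U\preceq w$ for $y\ge\varepsilon$.

\subsection{Estimates for the difference}

If $w_1,w_2$ are solutions, then $(w_1-w_2)_+$ is a subsolution of $\Delta-F''(w_1)$, because $F'$ is concave. Also $(\Delta-F''(w))(w\rho)=w\mathcal L\rho$, where $\mathcal L=\mathcal D_n+N\psi^{-2}$. The equation for $\psi$ gives
\[
\mathcal L\psi^q=\psi^q\Bigl(2q-\tfrac{qN}2(1-\psi^{-2})+q(q-\tfrac n2)G^2+N\psi^{-2}\Bigr).
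\]
Hence
\begin{equation}\label{eq:barriers}
\mathcal L(N-5-N\psi^{-2})\le-N\psi^{-2},\qquad\mathcal Lw^{-\gamma}\le(CN-c\gamma k^2)w^{-\gamma}.
\end{equation}
The second inequality holds for $0<\gamma\le1$. By \eqref{eq:grad} it also holds for $\gamma\le\frac32$ where $y\ge\ell$.

At a peak, $\mathcal L/n$ converges to $\Delta-x\cdot\nabla+1$ on $\mathbb R^2$. Separation of variables gives the following fact.
\begin{equation}\label{eq:OU}
\text{A solution of $\Delta\rho-x\cdot\nabla\rho+\rho=0$ that is $O(e^{3|x|^2/8})$ is linear.}
\end{equation}

Choose $\Psi:\mathbb R\to\mathbb R$ with $\Psi(t)=t-t_j+j\tilde T$ for $|t-t_j|\le T_*/4$, and with $|\Psi'-1|+\delta|\Psi''|\le Ca$. Let $\hat w(t,y)=\tilde w(\Psi(t),y)$.

\begin{lemma}\label{lem:crude}
$w-\hat w\preceq aU$ and $\delta\nabla(w-\hat w)\preceq aU$.
\end{lemma}

\begin{proof}
By \eqref{eq:local} and \eqref{eq:bdry}, $|\Delta\hat w-F'(\hat w)|\le Cak^2\hat w$, with $k$ computed from $\hat w$. Let $w_1$ be the supremum of $w$ on the support of this error. Then $w_1\le\min(e^{-cM},e^{CM}w_*)$. Let $m_0$ be the supremum of $h=|w-\hat w|$ on the balls $B(X_j,C\varepsilon)$ and on the corresponding balls for $\hat w$. Take $\gamma=M^{-1/2}$. By \eqref{eq:barriers} and the maximum principle outside the balls,
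\begin{equation}\label{eq:crude}
w-\hat w\le C(a+m_0)\,w\Bigl(N-5-N\psi^{-2}+\gamma^{-1}(w_1/w)^\gamma\Bigr).
\end{equation}
Here the last term absorbs the error. Where it fails to be a supersolution, it is $O(\sqrt Me^{-c\sqrt M})$ and is absorbed by the first inequality of \eqref{eq:barriers}. Exchanging $w$ and $\tilde w$ gives the analogous bound for $\hat w-w$.

Next, $\varepsilon|\nabla(w-\hat w)(X_j)|\le C\sqrt Ma$. Suppose that $m_0>0$ and $\sqrt Ma/m_0\to0$. At a suitable peak, $(w-\hat w)/(m_0w)$ then converges to a nonzero solution in \eqref{eq:OU} whose gradient vanishes at $0$. This is impossible. So $m_0\le C\sqrt Ma$, and the lemma follows from \eqref{eq:crude} and elliptic estimates.
\end{proof}

It therefore suffices to prove $A=0$. Suppose that $A>0$. Let $g_j$ be the translation $t\mapsto t+t_j$ followed by the hyperbolic translation along the line $t=t_j$ for which $g_j\tilde X_0=X_j$. Put $\tilde w_j=\tilde w\circ g_j^{-1}$ and
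\begin{align*}
Q_j&=\{|t-t_j|\le T_*/2,\ y\ge\ell+CA\},\\
Q_j^\kappa&=\{|t-t_j|\le T_*/2-\kappa\delta,\ y\ge\kappa\delta,\ R_j\le y_*+\delta/\kappa\}.
\end{align*}

\begin{lemma}\label{lem:cell}
On $Q_j$ we have $w-\tilde w_j\preceq aU_j$. For each $\kappa$ there is $c>0$ such that, on $Q_j^\kappa$ and for $i\le2$,
\[
\delta^i|\nabla^i(w-U_j)|+a^{-1}\delta^i|\nabla^i(w-\tilde w_j)|\le e^{-cM}\min(U_j,w_*).
\]
\end{lemma}

\begin{proof}
Let $h$ be $w-U_j$ or $(w-\tilde w_j)/a$. Then $\nabla h(X_j)=0$. On $\partial Q_j$ we have $U_j\lesssim w_*$ and $h\preceq U_j$. For the second choice of $h$, this follows from Lemma \ref{lem:crude} and \eqref{eq:local}: the maps involved differ by $O(A)$ in the coordinates $(t,y)$, and $\cosh y\preceq1$ on $\partial Q_j$.

Argue as in Lemma \ref{lem:crude}, with the second barrier in \eqref{eq:barriers} and with \eqref{eq:OU}. For every fixed $\gamma\in(0,\frac32]$ this gives
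\[
|h|\lesssim U_j(w_*/U_j)^\gamma\quad\text{on }Q_j .
\]
Letting $\gamma\to0$ gives $h\preceq U_j$. Taking $\gamma=\frac32$ proves the asserted bound where $R_j\le D/2-\kappa'\delta$, for any fixed $\kappa'>0$. It remains to show that $|h|\le e^{-cM}U_j$ on the rest of $Q_j^\kappa$, with $c$ independent of $\kappa'$.

Fix a small $\kappa_1$. Let $X\in Q_j^\kappa$ with $R_j(X)\ge D/2-\kappa_1\delta$. Consider the domain
\[
V=Q_j\cap B(X,C\delta/\kappa)\setminus B(X_j,D/2-2\kappa_1\delta).
\]
On $V$, the potential in the equation for $h$ is $(1+o(1))E'(R_j)^2$. Agmon's estimate \cite{A} gives
\[
|h(X)|\lesssim\sup_{X'\in\partial V}|h(X')|\,e^{-d(X,X')},
\]
where $d$ is the distance for the length element $E'(R_j)\dd s$. We have $d(X,X')\ge E(R_j(X))-E(R_j(X'))$. The excess is at least $cM$ if $X'$ is at distance at least $c\delta$ from the segment $[X_j,X]$. This covers all of $\partial V$ except the inner circle, where $|h|\le e^{-cM}U_j$ is already known. The bounds for derivatives follow by elliptic estimates.
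\end{proof}

\subsection{Tension, torque and pressure}

\begin{lemma}\label{lem:neck}
$\sup_j|y_j-\tilde y|\ge cA$.
\end{lemma}

\begin{proof}
Let $D_j=\dist(X_j,X_{j+1})$ and $\tilde D=\dist(\tilde X_0,\tilde X_1)$. We have
\[
\sinh^2\tfrac{D_j}2=\cosh y_j\cosh y_{j+1}\sinh^2\tfrac{T_j}2+\sinh^2\tfrac{y_{j+1}-y_j}2 .
\]
So it suffices to prove $D_j-\tilde D=o(A)$. Put $\rho_0=E(\tilde D/2)-E(D_j/2)$, which is $O(Ma)$. We must show that $\rho_0=o(Ma)$.

Let $g$ be the direct isometry that takes the midpoint and the direction of $[\tilde X_0,\tilde X_1]$ to those of $[X_j,X_{j+1}]$, and let $w^g=\tilde w\circ g^{-1}$. Let $x_1$ be the signed distance to the bisector of $X_j$ and $X_{j+1}$, and let $x_2$ be the Fermi coordinate along it. Consider the rectangle $|x_1|\le\kappa^3\delta$, $|x_2|\le\kappa\delta$ about the midpoint. On the sides $|x_1|=\kappa^3\delta$, Lemma \ref{lem:cell} gives
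\begin{equation}\label{eq:rho}
\log(w/w^g)=\rho_0+O(\kappa Ma).
\end{equation}
On the sides $|x_2|=\kappa\delta$ we have $w+a^{-1}|w-w^g|\le e^{-c\kappa^2M}w_*$, by Lemma \ref{lem:crude}.

In the rectangle $F'(w)/w\ge cNM$, and this quotient changes by $O(N|\rho|)$ when $w$ is multiplied by $e^\rho$. Hence, with $\gamma=Ca$, the functions
\[
e^{\rho_0\pm C\kappa Ma}\,w^g\,(w_*/w^g)^{\pm\gamma}
\]
are a supersolution and a subsolution. They bound $w$ on the boundary of the rectangle up to an additive error $ae^{-c\kappa^2M}w_*$, and hence also inside. So \eqref{eq:rho} holds within a distance $\kappa'\delta$ of the midpoint, for some $\kappa'>0$. By interior estimates, $|\nabla\log(w/w^g)|\le Ck\kappa Ma$ on a smaller such neighborhood.

Now compare $w$ with its reflection in the bisector. By Lemma \ref{lem:cell} and the maximum principle, they differ by at most $e^{-cM}w_*$ in the rectangle. So $\partial_1w=o(kw)$ on a segment $\Gamma$ of the bisector about the midpoint, of length comparable to $\delta$. By symmetry, $\partial_1w^g=0$ on $\Gamma$.

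Complete $\Gamma$ to a cut by two vertical pieces. These carry flux $O(e^{-cM}\cH)$. By Lemma \ref{lem:crude}, this flux differs from the corresponding one for $\tilde w$ by $O(ae^{-cM}\cH)$. Since the invariants agree, the fluxes of $\mathsf T_{\partial_t}(w)$ and $\mathsf T_{g_*\partial_t}(w^g)$ through $\Gamma$ have ratio $1+o(a)$.

The two Killing fields differ by $O(a)$ on $\Gamma$, and $F(w)\asymp k^2w^2$. The two flux densities are therefore positive and comparable to $k^2w^2$ and $k^2(w^g)^2$. Their ratio is $e^{2\rho_0+O(\kappa Ma)}$. If $\kappa Ma\ge1$, this follows from \eqref{eq:rho} alone; otherwise it follows from \eqref{eq:rho} and the gradient bound. Thus $|\rho_0|\le C\kappa Ma$ for every small $\kappa$.
\end{proof}

Let $t_{j\pm1/2}=\frac12(t_j+t_{j\pm1})$. With $L_t$ as in \eqref{eq:L}, define
\[
\beta_j^\pm=\frac{L_{t_{j\pm1/2}}(t_j)}\cH,\qquad\Pi_j=\frac1\cH\int_{t_{j-1/2}}^{t_{j+1/2}}P\cosh(t-t_j)\dd t .
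\]
Then \eqref{eq:L} gives the exact relations
\begin{align}
\beta_j^+-\beta_j^-&=\frac1\cH\int_{t_{j-1/2}}^{t_{j+1/2}}P\sinh(t-t_j)\dd t,\label{eq:jump}\\
\Pi_j&=\frac{\beta_j^+\cosh T_j-\beta_{j+1}^-}{\sinh T_j}+\frac{\beta_j^-\cosh T_{j-1}-\beta_{j-1}^+}{\sinh T_{j-1}}.\label{eq:balance}
\end{align}
For $\tilde w$, all the $\beta_j^\pm$ equal one number $\tilde\beta$, and $\tilde\Pi=2\tilde\beta\tanh(\tilde T/2)$. Put $b_j^\pm=\beta_j^\pm-\tilde\beta$.

On $[t_{j-1/2},t_{j+1/2}]$ we have $R_j(t,0)\ge y_*+c\delta$ when $|t-t_j|\ge T_*/8$. By \eqref{eq:bdry} and Lemma \ref{lem:crude}, for such $t$,
\begin{equation}\label{eq:tail}
P(t)+a^{-1}|P(t)-\tilde P(t-t_j)|\le e^{-cM}\delta\cH .
\end{equation}

\begin{lemma}\label{lem:torque}
$\tilde\beta=\tanh\tilde y+o(\delta)$ and $b_j^\pm=\tanh y_j-\tanh\tilde y+o(A)$. In particular $\tilde\Pi\asymp\delta^2$.
\end{lemma}

\begin{proof}
The field $K=K_{t_j}-\tanh y_j\,\partial_t$ generates rotations about $X_j$. So $KU_j=0$, and $|K|=\sinh R_j/\cosh y_j$. Let $X'=(t_j\pm T_*/4,\kappa\delta)$, with $\kappa$ so small that $R_j\ge y_*+c\delta$ at and below $X'$. Take the cut that runs vertically from the axis to $X_j$, then along the geodesic to $X'$, and then vertically to the boundary. The flux of $\mathsf T_K(w)$ through it is $L_{t_j\pm T_*/4}(t_j)-\cH\tanh y_j$.

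On the first two pieces apply \eqref{eq:diff} to $w$ and $\tilde w_j$. There $K\bar w=K(\bar w-U_j)$. So Lemma \ref{lem:cell} bounds both factors in each product by $e^{-cM}w_*$, up to powers of $\delta$ and the factors $a$ and $|K|$. Far up the vertical ray we use $w-\tilde w_j\preceq aU_j$ instead. Thus the two fluxes differ by $O(ae^{-cM}\tau)$. On the last piece, the flux differs from that of $\tilde w$ through the corresponding piece by the same amount, by Lemma \ref{lem:crude}.

The same computation with $U_j$ in place of $\tilde w_j$ shows that each total flux is $O(e^{-cM}\tau)$. Here we use that the stream function of $\mathsf T_K(U_j)$ is radial and is $\lesssim U_j^2$ at $X'$. Finally, $g_j$ carries the corresponding field for $\tilde w$ to $(1+O(A))K$. Since $\tau\approx\delta\cH$, the lemma follows from \eqref{eq:L} and \eqref{eq:tail}.
\end{proof}

\begin{lemma}\label{lem:pressure}
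If $\pm(y_j-\tilde y)\ge cA$, then
\[
\frac{\pm(\tilde\Pi-\Pi_j)}{\delta A}\to\infty,\qquad|b_j^+-b_j^-|\le\tanh(T_*/8)\,|\tilde\Pi-\Pi_j|+o(\delta^2A).
\]
\end{lemma}

\begin{proof}
Take the upper sign, and let $\hat w=\tilde w(\cdot-t_j,\cdot)$ on the box $|t-t_j|\le T_*/4$, $0\le y\le\kappa\delta$. On the top side, raising the peak by $cA$ increases the distance to it by at least $c'A$. So Lemma \ref{lem:cell} gives $w\le q\hat w$ there, with $q=e^{-cMa}$. On the lateral sides, $|w-q\hat w|\le ae^{-cM}e^{-E(y_*)}$ by Lemma \ref{lem:crude}, if $\kappa$ is small. Since $q<1$, the function $q\hat w$ is a supersolution, so $(w-q\hat w)_+$ is subharmonic. Taking the normal derivative on the bottom gives
\[
P(t)\le q^2\tilde P(t-t_j)+ae^{-cM}\delta\cH\qquad(|t-t_j|\le T_*/8).
\]
With \eqref{eq:tail} and $\tilde\Pi\asymp\delta^2$, this yields $\tilde\Pi-\Pi_j\ge c\delta^2\min(1,Ma)$, which is much larger than $\delta^2a=\delta A$. The same inequalities show that $P-\tilde P$ has one sign, up to a negligible error, and is concentrated on $|t-t_j|\le T_*/8$. So \eqref{eq:jump} gives the second assertion. For the lower sign use the subsolution $q^{-1}\hat w$.
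\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:II}]
Subtracting the relation for $\tilde w$ from \eqref{eq:balance} gives
\begin{equation}\label{eq:final}
\Pi_j-\tilde\Pi=\frac{b_j^+\cosh T_j-b_{j+1}^-}{\sinh T_j}+\frac{b_j^-\cosh T_{j-1}-b_{j-1}^+}{\sinh T_{j-1}}+O(\delta A).
\end{equation}
If $y_*\to\infty$, the right side is $O(A)$ for all $j$, by Lemma \ref{lem:torque}. This contradicts Lemmas \ref{lem:neck} and \ref{lem:pressure}.

If $y_*$ is bounded, then $\bar b=\sup|b_j^\pm|\ge cA$ by Lemmas \ref{lem:neck} and \ref{lem:torque}. Suppose that $\bar b=\sup b_j^\pm$; the other sign is symmetric. Choose $j$ with $\max(b_j^+,b_j^-)\ge\bar b-o(\delta^2A)$. Then $y_j-\tilde y\ge cA$ by Lemma \ref{lem:torque}. By \eqref{eq:final}, Lemma \ref{lem:pressure} and $T_*<2$,
\[
\tilde\Pi-\Pi_j\le(1+o(1))|b_j^+-b_j^-|\coth T_*+C\delta A\le\tfrac12(\tilde\Pi-\Pi_j)+C\delta A .
\]
This contradicts the first assertion of Lemma \ref{lem:pressure}. Hence $A=0$.
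\end{proof}

\section{Proofs of the main theorems}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem 1.1, Lemma 3.5 and Proposition 4.1]{WX}, the set $\mathscr C$ is connected and consists of $\phi$ and bumpy solutions. It contains a sequence whose periods converge to a positive limit and which tends to zero away from its peaks. Along that sequence $\cH\to0$. Since $\cH$ is continuous on $\mathscr C$, it takes every value in $(0,\cH(\phi)]$ there.

Let $v$ be any positive solution. Then $\cH(v)>0$ by Proposition \ref{prop:structure}. If $\cH(v)<\cH(\phi)$, choose $\tilde v\in\mathscr C$ with the same invariant. Otherwise let $\tilde v=\phi$. All the assertions follow if, for large $N$, $v$ is always a translate of $\tilde v$.

If not, there is a sequence of counterexamples with $N\to\infty$. The solutions $\phi$ are in Case I, since in Case II the core consists of separated pieces. By Proposition \ref{prop:loc}, the same is true of any sequence with $\cH(v)\ge\cH(\phi)$. So, along a subsequence, either Proposition \ref{prop:I} or Proposition \ref{prop:II} applies. This is a contradiction.
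\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:bdd}, every sequence $v(t_k+\cdot,\cdot)$ with $t_k\to\infty$ has a subsequence that converges in $C^2_{\mathrm{loc}}$, up to the boundary. The limit is a nonnegative solution of \eqref{eq:cyl} with invariant $H$.

If $H\ne0$, the limit is positive, so it is a translate of $v_H$ by Theorem \ref{thm:main}. Hopf's lemma turns the convergence into convergence of quotients.

If $H=0$, all limits vanish, so $v\to0$. The first Dirichlet eigenvalue of $-\Delta_{\mathbb S^{N-1}}+n^2/4$ on the hemisphere is $N^2/4$. The maximum principle therefore gives $v=O(e^{-\gamma t})$ for every $\gamma<N/2$. Hence $u(x)\to0$ as $x\to0$, and the singularity is removable.
\end{proof}

\end{document}
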